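\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Mat}{\mathrm{Mat}}
\DeclareMathOperator{\rk}{rk}
\newcommand{\ip}[2]{\langle #1,\,#2\rangle}

\title{Matrix Identities Need Branching Programs of Superpolynomial Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a nonzero noncommutative polynomial that vanishes on all $d\times d$ matrices over a field. We consider how small an algebraic branching program (ABP) for $f$ can be. Bogdanov and Wee \cite{BW05} conjectured that its size is exponential in $d$, but it has been open whether polynomial size is possible. In this paper, we show that it is not. Over every field, and with no restriction on the degree or on the number of variables, the size is at least $\exp\big(\Omega((\log d)^{4/3}/(\log\log d)^{1/3})\big)$. The same bound holds for formulas.

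Equivalently, matrices of dimension $s^{o(1)}$ suffice for black-box identity testing of ABPs of size $s$. As an application, an $s\times s$ linear matrix of noncommutative rank $s$ and commutative rank $s-1$ becomes invertible on matrices of dimension $s^{o(1)}$. Without the condition on the commutative rank, dimension $\Omega(\sqrt s)$ can be necessary \cite{DM17}. The exponential form of the conjecture remains open.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Let $X$ be a finite set of noncommuting variables and let $\F$ be a field. A polynomial $f\in\F\langle X\rangle$ is an \emph{identity} of $\Mat_d(\F)$ if it evaluates to zero whenever $d\times d$ matrices over $\F$ are substituted for the variables. The basic example is the standard polynomial
\[
\sum_{\pi\in S_{2d}}\mathrm{sgn}(\pi)\,x_{\pi(1)}x_{\pi(2)}\cdots x_{\pi(2d)}.
\]
Amitsur and Levitzki \cite{AL50} proved that it is an identity, and that no nonzero identity has smaller degree. It is computed by an algebraic branching program (ABP) with $4^d$ vertices.

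Identities are the obstacle to black-box identity testing in the noncommutative setting. Bogdanov and Wee \cite{BW05} gave a randomized test that evaluates the input on matrices whose dimension is about half its degree. For an ABP of size $s$ this dimension can be linear in $s$. They conjectured that every nonzero identity of $d\times d$ matrices needs ABPs of size exponential in $d$, in which case dimension $O(\log s)$ would be enough.

The difficulty is that a lower bound must cover \emph{every} identity. Nisan's rank method \cite{Nis91} determines the ABP size of a given homogeneous polynomial. But the identities form an ideal with members of arbitrarily large degree, and extracting a low-degree multilinear identity from one of them can increase the size exponentially. To our knowledge, no superpolynomial bound valid for all identities was known, even for formulas. Our main result is such a bound. Logarithms are to base $2$.

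\begin{theorem}\label{thm:main}
There is a constant $c_0>0$ such that the following holds for all sufficiently large $d$ and every field $\F$. Every ABP that computes a nonzero identity of $\Mat_d(\F)$ has size at least
\[
2^{\,c_0(\log d)^{4/3}/(\log\log d)^{1/3}}.
\]
\end{theorem}

\begin{remark}
We add two comments on the scope of the theorem.
\begin{enumerate}
\item We prove the bound for the Hankel rank of the identity, which is at most its ABP size. A formula with $s$ leaves has an ABP with at most $s+1$ vertices, so the bound holds for formulas as well.
\item The theorem shows that matrix identities have no polynomial-size ABPs. It does not prove the exponential bound conjectured in \cite{BW05}.
\end{enumerate}
\end{remark}

\paragraph{Identity testing with small matrices}
Theorem~\ref{thm:main} reduces the dimension in the test of Bogdanov and Wee below every fixed power of the size.

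\begin{theorem}\label{thm:pit}
There is a function
\[
\Delta(s)=2^{O((\log s)^{3/4}(\log\log s)^{1/4})}=s^{o(1)}
\]
with the following property. Let $f\neq0$ be a polynomial over a field $\F$ with Hankel rank at most $s$, for instance one computed by an ABP of size $s$, and let $d\ge\Delta(s)$. Then $f$ is not an identity of $\Mat_d(\F)$. If the matrix entries are chosen independently and uniformly from a set of at least $2s$ elements of $\F$, the value of $f$ is nonzero with probability at least $1/2$.
\end{theorem}

\paragraph{Linear matrices of corank one}
An $s\times s$ linear matrix $T=A_0+\sum_xA_x\,x$ has noncommutative rank $s$ if $A_0\otimes I_d+\sum_xA_x\otimes p_x$ is invertible for some tuple $(p_x)$ of $d\times d$ matrices. Derksen and Makam \cite{DM17} showed that $d=\max(1,s-1)$ always suffices over an infinite field, and that $d=\Omega(\sqrt s)$ is sometimes necessary. A much smaller dimension suffices when scalars already come within one of full rank.

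\begin{corollary}\label{cor:pencil}
Let $T$ be an $s\times s$ linear matrix of noncommutative rank $s$ over an infinite field. Suppose that $T$ has rank at least $s-1$ at some scalar point. Then, for every $d\ge\Delta(s+1)$, it is invertible at some tuple of $d\times d$ matrices.
\end{corollary}

\subsection{Proof Idea}\label{sec:idea}

We view a tuple of matrices as a weighted automaton, and look for a small automaton that \emph{detects} a given homogeneous polynomial $f$. A \emph{window} of $f$ is the polynomial left on an interval of positions after linear functionals are applied to the positions before it and to those after it.

Fix a prime $\delta$. Suppose that the product of the degree and the Hankel rank of $f$ is at most $P$ times the least such product for an identity of $\delta\times\delta$ matrices, where $P$ is a small power of $\delta$. We show that $f$ is then detected in dimension $\delta^{1+o(1)}$. Iterating this statement gives Theorem~\ref{thm:main}.

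The automata we use consist of blocks of $\delta$ states. Letters are read inside a block, and we keep count of the jumps between blocks. If every window of degree $L$ is detected with $n$ blocks, then concatenating $k$ automata detects every window of degree $kL$ with $kn$ blocks. To do better, the $k$ pieces must share their states. This raises two problems.

\paragraph{Different pieces may need different automata}
This is the easier problem. A halving argument shows that the $k$ automata can be chosen with only polylogarithmically many distinct members (Lemma~\ref{lem:recycle}).

\paragraph{Shared states forget the order of the pieces}
After each piece we place a \emph{separator}, a much smaller automaton with states of its own. The combined automaton visits the separators in all possible orders, and the contributions of these orders may cancel.

To single out one order, we attach the separators through vectors $u_l,v_l\in\F^\delta$. A piece that leads from separator $j$ to separator $l$ contributes a factor $v_jWu_l$, for some $\delta\times\delta$ matrix $W$. If only few matrices $W$ occur, the vectors can be chosen so that this factor vanishes unless $l=j+1$. This is in the spirit of Amitsur's use of locally independent operators \cite{Ami65}. However, the Hankel rank of $f$ is far larger than $\delta^2$, so the matrices that occur may well span all of $\Mat_\delta(\F)$.

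\paragraph{Few matrices occur in the leading term}
The central step is Lemma~\ref{lem:narrow}. We grade $\Mat_\delta(\F)$ by the clock and shift matrices, so that each term has a \emph{weight} in $\N^2$ that determines its matrix $W$. We keep only the terms that minimize, in this order, the number of jumps in the pieces, the lengths of certain free stretches inside the separators, and the weight.

Minimality has two consequences. First, the window of $f$ on such a free stretch is an identity of $\delta\times\delta$ matrices, for otherwise we could save a jump. It therefore has large Hankel rank. Second, terms with different weights to the left of the stretch give the diagonal blocks of a block triangular matrix, whose rank is at most the Hankel rank of $f$. The ranks of these windows add up, and so there are few weights.

\subsection{Other Related Results}\label{sec:related}

Arvind, Joglekar, Mukhopadhyay and Raja \cite{AJMR19} showed that a nonzero polynomial with $t$ monomials is detected in dimension $O(\log t)$. This is the analogue of the conjecture for sparsity. They too regard matrices as automata that isolate part of the polynomial.

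Deterministic testing of ABPs has been studied with the aim of reducing the number of evaluations. Raz and Shpilka \cite{RS05} gave a polynomial-time white-box algorithm, and Forbes and Shpilka \cite{FS13} gave quasipolynomial-size hitting sets. A single explicit hitting point of polynomial dimension is now known for formulas \cite{OAI26}; see \cite{Lu26} for ABPs. Our result concerns the dimension, and does not give explicit matrices.

Exponential lower bounds for noncommutative circuits were obtained recently; see Raz \cite{Raz26} and the references there. They concern particular polynomials. Lower bounds for all members of an ideal were proved in the commutative setting by Andrews and Forbes \cite{AF22}, for determinantal ideals.

\subsection*{Organization}
Section~\ref{sec:prelim} sets up windows, block automata and their grading. Section~\ref{sec:step} shows how pieces can share states. Section~\ref{sec:main} proves the results stated above, and Section~\ref{sec:discussion} lists some questions.

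\section{Background and Notation}\label{sec:prelim}

We write $[k]=\{1,\dots,k\}$ and $\N=\{0,1,\dots\}$. Tuples of integers are ordered lexicographically. For a series $\phi$ and a word $w$, the coefficient of $w$ in $\phi$ is $\phi_w$. For a polynomial $f$ we put $\ip f\phi=\sum_wf_w\phi_w$, and we apply this pairing entrywise to matrices of series.

\subsection{Branching Programs, Hankel Rank and Windows}

An \emph{ABP} is a directed acyclic graph with a source and a sink, whose edges carry affine linear forms in $X$. It computes the sum, over all paths from the source to the sink, of the ordered product of the labels. Its \emph{size} is the number of vertices.

The \emph{Hankel rank} $\rk(f)$ of a series $f$ is the rank of the matrix $(f_{uv})$, indexed by pairs of words. Equivalently, it is the dimension of the span of the series $u^{-1}f=\sum_vf_{uv}v$. The following properties are standard; compare \cite{Nis91}.

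\begin{fact}\label{fact:rank}
Let $f\ne0$.
\begin{enumerate}
\item If $f$ has an ABP of size $s$, then $\rk(f)\le s$.
\item If $f$ is a polynomial, then $\deg f<\rk(f)$.
\item The lowest nonzero homogeneous component of $f$ has Hankel rank at most $\rk(f)$.
\end{enumerate}
\end{fact}

\begin{proof}
For (1), consider the $s$ polynomials computed from the vertices to the sink. By induction from the sink, their span is closed under $h\mapsto x^{-1}h$. For (2), the prefixes $u$ of a longest word in the support give polynomials $u^{-1}f$ of distinct degrees. For (3), let $N$ be the lowest degree. Group the rows and columns of length at most $N$ by length. The blocks with $|u|+|v|<N$ vanish, and those with $|u|+|v|=N$ form the Hankel matrix of the component.
\end{proof}

\begin{definition}
Let $g,U,V$ be homogeneous polynomials. The homogeneous polynomial
\[
g[U,V]=\sum_w\ip g{UwV}\,w
\]
is called a \emph{window} of $g$.
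\end{definition}

We have $\ip{g[U,V]}\psi=\ip g{U\psi V}$. The polynomial $g=g[1,1]$ is a window of itself, and a window of a window of $g$ is a window of $g$. For arbitrary families of polynomials $(U_i)$ and $(V_j)$, the matrix $(\ip g{U_iV_j})$ arises from the Hankel matrix by linear operations on rows and columns. Hence
\begin{equation}\label{eq:rank}
\operatorname{rank}\big(\ip g{U_iV_j}\big)_{i,j}\le\rk(g).
\end{equation}
In particular, windows of $g$ have Hankel rank at most $\rk(g)$.

\subsection{Block Automata}\label{sec:automata}

From here to the end of Section~\ref{sec:step}, the field $\F$ is algebraically closed and $\delta$ is a prime different from its characteristic.

\begin{definition}
An \emph{$n$-block automaton} is a pair $\theta=(p,J)$. Here $p=(p_x)_{x\in X}$ is a tuple of block diagonal matrices, each with $n$ blocks of order $\delta$, and $J$ is an arbitrary matrix of order $n\delta$. We put
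\[
G=\Big(I-\sum_xp_x\,x\Big)^{-1}=\sum_wp_w\,w,
\]
where $p_w$ is the product of the $p_x$ along $w$. The space $\T(n,\kappa)$ is spanned by the homogeneous components of the entries of $(GJ)^c$, over all $n$-block automata and all $0\le c\le\kappa$. It \emph{detects} a polynomial $g$ if $\ip g\phi\ne0$ for some $\phi\in\T(n,\kappa)$.
\end{definition}

The spaces $\T(n,\kappa)$ are graded, and they increase with $n$ and $\kappa$. A \emph{small test} is a homogeneous element of $\T(1,1)$. The constant $1$ is a small test. Since $\ip gG=g(p)$, a homogeneous polynomial is an identity of $\Mat_\delta(\F)$ if and only if it is orthogonal to all small tests.

We shall often use the following \emph{replacement step}. Suppose that $\ip g{UwV}\neq0$, where $g,U,V$ are homogeneous and $w$ is a word, and that $\T(n,\kappa)$ detects the nonzero window $g[U,V]$. Then $\ip g{U\psi V}\ne0$ for some homogeneous $\psi\in\T(n,\kappa)$ of degree $|w|$.

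\begin{lemma}\label{lem:sound}
If $\T(n,\kappa)$ detects a homogeneous polynomial $f$, then $f$ is not an identity of $\Mat_{n\delta}(\F)$.
\end{lemma}

\begin{proof}
Suppose that $f$ is an identity. Its constant term is zero, which deals with $c=0$. Let $y$ be a commuting indeterminate and put $q_x=(I-yJ)^{-1}p_x$. Then
\[
\sum_{c\ge1}y^c(GJ)^c=y\Big(I-yJ-\sum_xp_x\,x\Big)^{-1}J=y\Big(\sum_wq_w\,w\Big)(I-yJ)^{-1}J.
\]
Pairing with $f$ gives $y\,f(q)(I-yJ)^{-1}J$. This is zero, because an identity over an infinite field remains one over every commutative $\F$-algebra.
\end{proof}

The next lemma allows us to extract coefficients.

\begin{lemma}\label{lem:extract}
Let $(p,J)$ be an $n$-block automaton with entries in a commutative $\F$-algebra $\Lambda$. Let $\xi$ be a row and $\eta$ a column over $\Lambda$, and let $\chi:\Lambda\to\F$ be linear. Then every homogeneous component of $\chi(\xi(GJ)^c\eta)$ lies in $\T(n,c)$.
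\end{lemma}

\begin{proof}
Let $h$ be homogeneous and orthogonal to $\T(n,c)$. The entries of $\ip h{(GJ)^c}$ are polynomials in the entries of $p$ and $J$. They vanish at all points over $\F$, hence identically. So $h$ is orthogonal to $\chi(\xi(GJ)^c\eta)$. The claim follows by duality in each degree.
\end{proof}

\begin{lemma}[Gluing]\label{lem:glue}
\leavevmode
\begin{enumerate}
\item We have $\T(n,\kappa)\cdot\T(n',\kappa')\subseteq\T(n+n',\kappa+\kappa')$.
\item Let $(p,J)$ be an $n$-block automaton over $\F[z_1,z_2]$, and put $H=\sum_{c\ge0}y^c(GJ)^c$. Let $u_1,\dots,u_k$ be columns and $v_0,\dots,v_{k-1}$ rows over $\F$, and let $\zeta_1,\dots,\zeta_k\in\T(n',\kappa')$. Put
\begin{equation}\label{eq:xi}
\Xi=\sum_\pi\ \prod_{j=1}^k\Big(\big(v_{\pi(j-1)}Hu_{\pi(j)}\big)\,\zeta_{\pi(j)}\Big),
\end{equation}
where $\pi$ ranges over the permutations of $\{0,\dots,k\}$ that fix $0$ and $k$, and the product is taken in increasing order of $j$. Then every homogeneous component of the coefficient of $y^cz_1^{\omega_1}z_2^{\omega_2}$ in $\Xi$ lies in $\T(n+kn',c+k\kappa')$.
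\end{enumerate}
\end{lemma}

\begin{proof}
We prove (2) first. By multilinearity, we may assume that $\zeta_l$ is the component of degree $\lambda_l$ of $\xi_l(G_lJ_l)^{c_l}\eta_l$, for an $n'$-block automaton and some $c_l\le\kappa'$. Multiply the letter matrices of this automaton by an indeterminate $t_l$, and multiply $J_l$ by an indeterminate $y_l$. With $H_l=(I-G_lJ_l)^{-1}$, the polynomial $\zeta_l$ is now the coefficient of $t_l^{\lambda_l}y_l^{c_l}$ in $\xi_lH_l\eta_l$.

Let $(\mathbf p,\mathbf J)$ be the direct sum of $(p,yJ)$ and these $k$ automata, and let $\mathbf G$ be its series. Then $\mathbf H=(I-\mathbf G\mathbf J)^{-1}$ is the direct sum of $H,H_1,\dots,H_k$. Pad all vectors with zeros. Using commuting elements $\epsilon_l,\epsilon'_l$ of square zero, put
\[
E=\sum_{l=1}^k\epsilon_l\,u_l\xi_l+\sum_{l=1}^{k-1}\epsilon'_l\,\eta_lv_l.
\]
The matrix $E$ is nilpotent, and
\begin{equation}\label{eq:network}
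\sum_{a\ge0}\mathbf H(E\mathbf H)^a=(I-\mathbf G\mathbf J-E)^{-1}=(I-E)^{-1}\sum_{a\ge0}\big(\mathbf G\,\mathbf J(I-E)^{-1}\big)^a.
\end{equation}
Multiply by $v_0$ on the left and by $\eta_k$ on the right, and take the coefficient of the product of all the $\epsilon_l$ and $\epsilon'_l$. On the left we obtain the sum over walks that enter each of the $k$ automata exactly once and end in the last one. This is $\Xi$ with $\xi_lH_l\eta_l$ in place of $\zeta_l$.

Now take the coefficient of $y^cz_1^{\omega_1}z_2^{\omega_2}\prod_lt_l^{\lambda_l}y_l^{c_l}$. On the right of \eqref{eq:network}, only the term with $a=c+\sum_lc_l$ contributes. Lemma~\ref{lem:extract}, applied to the automaton $(\mathbf p,\mathbf J(I-E)^{-1})$, gives (2).

For (1), use \eqref{eq:network} for a direct sum of two automata with $E=\epsilon\,\eta_1\xi_2$. The coefficient of $\epsilon$, taken between $\xi_1$ and $\eta_2$, is $(\xi_1H_1\eta_1)(\xi_2H_2\eta_2)$. The rest of the argument is unchanged.
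\end{proof}

\subsection{The Clock and Shift Grading}\label{sec:weyl}

Let $\varepsilon\in\F$ be a primitive $\delta$-th root of unity, and let $(e_i)_{i\in\Z_\delta}$ be the standard basis of $\F^\delta$. Define $Se_i=e_{i+1}$ and $Ce_i=\varepsilon^ie_i$. For $\omega=(a,b)\in\Z^2$, put $W_\omega=S^aC^b$ and $z^\omega=z_1^az_2^b$. The matrix $W_\omega$ depends only on $\omega$ modulo $\delta$, and $W_\omega W_{\omega'}$ is a nonzero multiple of $W_{\omega+\omega'}$. The matrices $W_\omega$ with $\omega\in\{0,\dots,\delta-1\}^2$ form a basis of $\Mat_\delta(\F)$.

\begin{lemma}\label{lem:address}
Let $\mathcal G\subseteq\Z_\delta^2$ have at most $q$ elements, and suppose that $\delta>kq^3$. Then there are $\bar u_1,\dots,\bar u_k\in\F^\delta$ such that the vectors $W_\omega\bar u_l$, for $\omega\in\mathcal G$ and $l\in[k]$, are linearly independent.
\end{lemma}

\begin{proof}
Choose a nonzero $h\in\Z_\delta$ such that no difference of two first coordinates of elements of $\mathcal G$ equals $ih$ with $1\le i<kq$. This excludes fewer than $kq^3$ values, so $h$ exists. Put $\bar u_l=\sum_{(l-1)q\le i<lq}e_{ih}$. Then
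\[
W_{(a,b)}\bar u_l=\sum_{(l-1)q\le i<lq}\varepsilon^{bhi}\,e_{ih+a}.
\]
Different pairs $(a,l)$ give disjoint supports. For a fixed pair, the at most $q$ vectors are independent by the Vandermonde determinant, since the nodes $\varepsilon^{bh}$ are distinct.
\end{proof}

Let $\theta=(p,J)$ be an $n$-block automaton. Expand each $\delta\times\delta$ block of each $p_x$ and of $J$ in the above basis, and multiply the coefficient of $W_\omega$ by $z^\omega$. This gives an automaton $\tilde\theta=(\tilde p,\tilde J)$ over $\F[z_1,z_2]$, with series $\tilde G$. For $a,a'\in[n]$, the $(a,a')$ block of $(\tilde G\tilde J)^c$ has the form
\begin{equation}\label{eq:piece}
\sum_{\lambda\in\N,\ \omega\in\N^2}\phi^{a,a'}_{c,\lambda,\omega}(\theta)\;z^\omega\,W_\omega,
\end{equation}
where $\phi^{a,a'}_{c,\lambda,\omega}(\theta)\in\F\langle X\rangle$ is homogeneous of degree $\lambda$.

\begin{definition}
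We call $\phi^{a,a'}_{c,\lambda,\omega}(\theta)$ an \emph{$n$-block piece} of \emph{cost} $c$ and \emph{weight} $\omega$. The automaton and the indices are regarded as part of the piece.
\end{definition}

\begin{lemma}\label{lem:pieces}
The $n$-block pieces have the following properties.
\begin{enumerate}
\item Every element of $\T(n,\kappa)$ is a linear combination of pieces of cost at most $\kappa$.
\item A nonzero piece of cost $0$ has weight $0$. For a nonzero piece of cost $c$ and degree $\lambda$, both coordinates of the weight are at most $\delta(c+\lambda)$.
\item A piece of cost $c\ge1$ is a linear combination of products $\phi'\sigma$, where $\phi'$ is a piece of cost $c-1$ and $\sigma$ is a small test.
\item The polynomial ring in the coordinates of $\theta$ has an $\N^4$-grading for which the coefficients of $\phi^{a,a'}_{c,\lambda,\omega}(\theta)$ are homogeneous of multidegree $(c,\lambda,\omega)$.
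\end{enumerate}
\end{lemma}

\begin{proof}
For (1), set $z_1=z_2=1$ in \eqref{eq:piece}. Part (2) is immediate from the definition. For (3), write $(\tilde G\tilde J)^c=(\tilde G\tilde J)^{c-1}\tilde G\tilde J$. A block of $\tilde G\tilde J$ involves only one diagonal block of $\tilde p$, so its coefficients are small tests by Lemma~\ref{lem:extract}. For (4), give the coefficient of $W_\omega$ in a block of $p_x$ the multidegree $(0,1,\omega)$, and the coefficient of $W_\omega$ in a block of $J$ the multidegree $(1,0,\omega)$.
\end{proof}

\section{Sharing States Between Pieces}\label{sec:step}

In this section we prove the inductive step. It multiplies the degree by $k$, while the main term in the number of blocks grows only by a factor $r$ that is logarithmic in $k$.

\begin{proposition}\label{prop:step}
Let $f$ be a nonzero homogeneous polynomial of Hankel rank $m$. Let $P,k,L,\ell,B$ be positive integers with $2kL\le B\ell$. Assume the following.
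\begin{enumerate}
\item[(a)] Every nonzero window of $f$ that is an identity of $\Mat_\delta(\F)$ has Hankel rank at least $m/P$.
\item[(b)] $\T(n_1,\kappa_1)$ detects every nonzero window of $f$ of degree at most $L$.
\item[(c)] $\T(n_2,\kappa_2)$ detects every nonzero window of $f$ of degree at most $\ell$.
\end{enumerate}
Put
\[
\rho=1+kP(B+1)(k\kappa_1+1),\qquad M=m\big(\delta(k\kappa_1+m)+1\big)^3.
\]
Suppose that $\delta>k^7\rho^6$, and let $r\ge1+\lceil\log k\rceil\log M$ be an integer. Then every nonzero window of $f$ of degree at most $kL$ is detected by
\[
\T\big(rn_1+k(B+n_2),\ k\kappa_1+k(B+\kappa_2)\big).
\]
\end{proposition}

\subsection{Few Distinct Automata Suffice}

We begin with a general lemma. It combines the halving scheme used for hitting sets in \cite{FS13} with a diagonal submatrix argument of the kind used for the two-families theorem \cite{Lov77}.

\begin{lemma}\label{lem:recycle}
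Let $\Theta$ be a finite-dimensional vector space over $\F$, and let $\Psi$ be a nonzero polynomial on $\Theta^k$. Suppose that, for each $1\le j<k$, the matrix of values of $\Psi$ with rows $(\theta_1,\dots,\theta_j)$ and columns $(\theta_{j+1},\dots,\theta_k)$ has rank at most $M$. Then $\Psi$ is nonzero at a point with at most $1+\lceil\log k\rceil\log M$ distinct coordinates $\theta_j$.
\end{lemma}

\begin{proof}
We use induction on $k$, the case $k=1$ being trivial. Split the coordinates into two halves of size at most $\lceil k/2\rceil$. Start from a point where $\Psi\ne0$. Apply the induction hypothesis to the left half with the right half fixed, and then to the right half with the new left half fixed. Each half now takes at most $t=\lfloor1+(\lceil\log k\rceil-1)\log M\rfloor$ distinct values.

Keep the pattern of repetitions in each half and let the values vary. This gives a nonzero polynomial $F(\alpha;\beta)$ on $\Theta^t\times\Theta^t$, whose matrix of values has rank at most $M$. Choose an inclusion-minimal set $I\subseteq[t]$ such that $F$ does not vanish identically on the subspace
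\[
Y=\{(\alpha,\beta):\alpha_i=\beta_i\text{ for all }i\notin I\}.
\]
For $K\subseteq I$, let $\gamma^K\in\Theta^t$ have coordinates $\beta_i$ for $i\in K$ and $\alpha_i$ for $i\notin K$. Each $F(\gamma^K;\gamma^{I\setminus K})$ is a nonzero polynomial on $Y$, because it arises from $F$ by exchanging coordinates. Choose a point of $Y$ at which all of them are nonzero.

If $K'\ne I\setminus K$, then $\gamma^K$ and $\gamma^{K'}$ agree outside $I$ and also in some coordinate of $I$. By minimality, $F(\gamma^K;\gamma^{K'})=0$. So the matrix $(F(\gamma^K;\gamma^{K'}))$ has rank $2^{|I|}$, and $|I|\le\log M$. The chosen point has at most $t+|I|$ distinct coordinates.
\end{proof}

\subsection{Optimal Configurations}

For the rest of the section we assume the hypotheses of Proposition~\ref{prop:step}, and fix a nonzero window $g$ of $f$ of degree at most $kL$. Thus $\deg g<\rk(g)\le m$. By a piece we mean an $n_1$-block piece.

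\begin{definition}
A \emph{separator} is a product
\[
\zeta=\sigma_1\cdots\sigma_i\;w\;\sigma_{i+1}\cdots\sigma_B,\qquad 0\le i\le B,
\]
together with this factorization. Here $\sigma_1,\dots,\sigma_B$ are small tests and $w$ is a word of length at most $\ell$. We call $w$ the \emph{buffer} and $i$ the \emph{offset}.

A \emph{configuration} is a sequence $(\phi_1,\zeta_1,\dots,\phi_k,\zeta_k)$ of pieces $\phi_j$ and separators $\zeta_j$ such that
\[
\ip g{\phi_1\zeta_1\cdots\phi_k\zeta_k}\neq0.
\]
Its \emph{value} is the tuple in $\N\times\N\times\N^2$ consisting of the total cost of the pieces, the total length of the buffers, and the total weight of the pieces.
\end{definition}

There is a configuration of total cost at most $k\kappa_1$. Indeed, cut a word in the support of $g$ into $k$ factors of length at most $L$. Replace them one at a time by pieces of cost at most $\kappa_1$, using hypothesis (b), the replacement step and Lemma~\ref{lem:pieces}(1). Take every separator equal to $1$.

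Let $(c^*,b^*,\omega^*)$ be the lexicographically least value of a configuration. Then $c^*\le k\kappa_1$. A configuration with this value is called \emph{optimal}.

Consider a configuration whose $j$-th separator is $\sigma_1\cdots\sigma_i\,w\,\sigma_{i+1}\cdots\sigma_B$. Its \emph{left part} and \emph{right part} at $j$ are
\[
U=\phi_1\zeta_1\cdots\phi_j\,\sigma_1\cdots\sigma_i,\qquad V=\sigma_{i+1}\cdots\sigma_B\,\phi_{j+1}\zeta_{j+1}\cdots\phi_k\zeta_k.
\]
The window $g[U,V]$ is nonzero, since its coefficient at $w$ is nonzero.

\begin{lemma}\label{lem:hard}
Suppose that the $j$-th piece of an optimal configuration has positive cost. Let $U,V$ be the left and right parts at $j$. Then $g[U,V]$ is an identity of $\Mat_\delta(\F)$.
\end{lemma}

\begin{proof}
Otherwise the $j$-th buffer can be replaced by a small test, keeping the pairing with $g$ nonzero. By Lemma~\ref{lem:pieces}(3), we can also replace $\phi_j$ by a product $\phi'\sigma$, where $\phi'$ has cost one less and $\sigma$ is a small test.

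Now $\phi'$ is followed by $B+2$ small tests of total degree at most $kL$. They form $B+1$ adjacent pairs, whose degrees sum to at most $2kL$. So some adjacent pair has degree at most $2kL/(B+1)\le\ell$. Expand the product of this pair into words, and keep one word for which the pairing stays nonzero. That word and the other $B$ small tests form a separator. We have obtained a configuration of total cost $c^*-1$, a contradiction.
\end{proof}

\subsection{Bounding the Number of Weights}

For a sequence $(b_1,\dots,b_j)$, consider the optimal configurations whose first $j$ buffers have these lengths. Let $\Omega(b_1,\dots,b_j)\subseteq\N^2$ be the set of total weights of their first $j$ pieces. For the empty sequence this set is $\{0\}$.

\begin{lemma}\label{lem:narrow}
For all $0\le j\le k$ and all $b_1,\dots,b_j$, we have $|\Omega(b_1,\dots,b_j)|\le\rho$.
\end{lemma}

\begin{proof}
By induction on $j$, it is enough to show that
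\[
|\Omega(b_1,\dots,b_j)\setminus\Omega(b_1,\dots,b_{j-1})|\le P(B+1)(k\kappa_1+1).
\]
For each element of this difference, pick an optimal configuration that realizes it. Its $j$-th piece has nonzero weight, and hence positive cost by Lemma~\ref{lem:pieces}(2). Group these configurations according to the total cost of the first $j$ pieces and the offset of the $j$-th separator. There are at most $(k\kappa_1+1)(B+1)$ groups. We show that each has at most $P$ members.

Number the members of one group by $\mu=1,\dots,h$. Let $U_\mu,V_\mu$ be their left and right parts at $j$. Let $t_\mu=\deg U_\mu$, and let $\nu_\mu$ be the total weight of the first $j$ pieces. The $\nu_\mu$ are distinct, so we can choose the numbering to make $(-t_\mu,\nu_\mu)$ strictly increasing. We claim that
\begin{equation}\label{eq:triangular}
\ip g{U_\mu\,w\,V_{\mu'}}=0\qquad\text{for all words $w$ and all }\mu<\mu'.
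\end{equation}
Suppose that this pairing is nonzero. Comparing degrees gives $|w|=b_j+t_{\mu'}-t_\mu\le b_j\le\ell$. The two offsets agree, so $U_\mu wV_{\mu'}$ is the product of a configuration whose $j$-th buffer is $w$. The two members also agree in the total cost of the first $j$ pieces and in the lengths of the first $j$ buffers. Hence the new configuration has value
\[
\big(c^*,\ \ b^*+t_{\mu'}-t_\mu,\ \ \omega^*+\nu_\mu-\nu_{\mu'}\big).
\]
Since $(-t_\mu,\nu_\mu)<(-t_{\mu'},\nu_{\mu'})$, this is less than $(c^*,b^*,\omega^*)$. The contradiction proves \eqref{eq:triangular}.

Consider the matrix with rows $(\mu,w_1)$, columns $(\mu',w_2)$ and entries $\ip g{U_\mu w_1w_2V_{\mu'}}$. By \eqref{eq:rank}, its rank is at most $m$. By \eqref{eq:triangular}, it is block triangular. Its $\mu$-th diagonal block is the Hankel matrix of $g[U_\mu,V_\mu]$. This is a nonzero window of $f$, and it is an identity of $\Mat_\delta(\F)$ by Lemma~\ref{lem:hard}. Hypothesis (a) now gives
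\[
m\ \ge\ \sum_{\mu=1}^h\rk\big(g[U_\mu,V_\mu]\big)\ \ge\ hm/P.
\]
Therefore $h\le P$.
\end{proof}

\subsection{Constructing the Automaton}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Fix an optimal configuration. Let its $j$-th piece have block indices $a_j,a'_j$ and weight $\omega_j$, and let its $j$-th buffer have length $b_j$.

\medskip\noindent\emph{Step 1: the separators.}
By hypothesis (c), we can replace the buffers one at a time by homogeneous elements of $\T(n_2,\kappa_2)$ of the same degrees, keeping the pairing with $g$ nonzero. From now on, $\zeta_j$ denotes the resulting $j$-th product. It is a linear combination of separators with buffer length $b_j$. By Lemma~\ref{lem:glue}(1), it lies in $\T(B+n_2,B+\kappa_2)$.

\medskip\noindent\emph{Step 2: the pieces.}
For $n_1$-block automata $\theta_1,\dots,\theta_k$, define
\[
\Psi(\theta_1,\dots,\theta_k)=\sum\Big\langle g,\ \prod_{j=1}^k\big(\phi^{a_j,a'_j}_{c_j,\lambda_j,\omega'_j}(\theta_j)\,\zeta_j\big)\Big\rangle.
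\]
The sum is over all $(c_j,\lambda_j,\omega'_j)_{j\in[k]}$ such that
\[
\sum_jc_j=c^*,\qquad\sum_j\omega'_j=\omega^*,\qquad\omega'_j\equiv\omega_j\pmod\delta\quad\text{for all }j.
\]
By Lemma~\ref{lem:pieces}(4), different summands involve disjoint sets of monomials in the coordinates of $\theta_1,\dots,\theta_k$. The summand coming from our configuration is nonzero. So $\Psi$ is a nonzero polynomial.

Fix $j$, and group the summands by the total cost and the total weight of their first $j$ pieces. By Lemma~\ref{lem:pieces}(2), there are at most $(\delta(k\kappa_1+m)+1)^3$ groups. Each group sums to an expression $\ip g{UV}$, where $U$ depends only on $\theta_1,\dots,\theta_j$ and $V$ only on the remaining automata. By \eqref{eq:rank}, the polynomial $\Psi$ satisfies the hypothesis of Lemma~\ref{lem:recycle} with the stated $M$. Hence we can fix $\theta_1,\dots,\theta_k$, with at most $r$ distinct members, such that $\Psi(\theta_1,\dots,\theta_k)\ne0$.

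Let $\theta$ be the direct sum of the distinct members. It has at most $rn_1$ blocks.

\medskip\noindent\emph{Step 3: the connecting vectors.}
Let $\mathcal G\subseteq\Z_\delta^2$ consist of the residues of all differences $\nu-\nu'$ with
\[
\nu\in\Omega(b_1,\dots,b_{j-1},b_l),\qquad\nu'\in\Omega(b_1,\dots,b_{j-1}),\qquad j,l\in[k].
\]
This set contains the residue of each $\omega_j$. By Lemma~\ref{lem:narrow}, it has at most $k^2\rho^2$ elements. Since $\delta>k^7\rho^6$, Lemma~\ref{lem:address} gives columns $\bar u_1,\dots,\bar u_k$ for which the vectors $W_\omega\bar u_l$ are independent. We can therefore choose rows $\bar v_0,\dots,\bar v_{k-1}$ such that, for all $\omega\in\mathcal G$ and $j,l\in[k]$,
\begin{equation}\label{eq:ports}
\bar v_{j-1}W_\omega\bar u_l=\begin{cases}1&\text{if }l=j\text{ and }\omega\equiv\omega_j\pmod\delta,\\0&\text{otherwise.}\end{cases}
\end{equation}
Let $v_{j-1}$ be $\bar v_{j-1}$ placed in block $a_j$ of the summand $\theta_j$ of $\theta$, with zeros elsewhere. Similarly, let $u_j$ be $\bar u_j$ placed in block $a'_j$ of that summand.

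\medskip\noindent\emph{Step 4: only one order survives.}
Form the series $\Xi$ in \eqref{eq:xi} from $\tilde\theta$, these vectors and $\zeta_1,\dots,\zeta_k$. Let $\psi$ be the component of degree $\deg g$ of the coefficient of $y^{c^*}z^{\omega^*}$ in $\Xi$. By Lemma~\ref{lem:glue}(2), the polynomial $\psi$ lies in the space named in the proposition. It remains to show that $\ip g\psi\ne0$.

Each block of a power of $\tilde G\tilde J$ is either zero or a block belonging to one summand of $\theta$. So, by \eqref{eq:piece}, the number $\ip g\psi$ is a sum of terms
\begin{equation}\label{eq:term}
\ip g{\phi'_1\zeta_{\pi(1)}\cdots\phi'_k\zeta_{\pi(k)}}\ \prod_{j=1}^k\bar v_{\pi(j-1)}W_{\omega'_j}\bar u_{\pi(j)}.
\end{equation}
Here $\phi'_j$ is a piece of weight $\omega'_j$, the total cost is $c^*$, and the total weight is $\omega^*$.

Take a nonzero term. Expanding the $\zeta_l$ into separators yields a configuration with these pieces and with buffer lengths $b_{\pi(1)},\dots,b_{\pi(k)}$. Its total buffer length is $b^*$, so it is optimal.

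We show by induction on $j$ that $\pi(j)=j$ and $\omega'_j\equiv\omega_j\pmod\delta$. Suppose that $\pi(i)=i$ for all $i<j$. Then
\[
\omega'_1+\dots+\omega'_{j-1}\in\Omega(b_1,\dots,b_{j-1}),\qquad\omega'_1+\dots+\omega'_j\in\Omega(b_1,\dots,b_{j-1},b_{\pi(j)}).
\]
So the residue of $\omega'_j$ lies in $\mathcal G$. The factor $\bar v_{j-1}W_{\omega'_j}\bar u_{\pi(j)}$ in \eqref{eq:term} is nonzero, and \eqref{eq:ports} completes the induction.

Thus only the terms with $\pi$ the identity and $\omega'_j\equiv\omega_j$ for all $j$ can contribute. In these terms the product in \eqref{eq:term} equals $1$, and they are exactly the summands of $\Psi$. Hence $\ip g\psi=\Psi(\theta_1,\dots,\theta_k)\neq0$.
\end{proof}

\section{Proofs of the Main Theorems}\label{sec:main}

\subsection{The Recursion}

In this subsection $\F$ is algebraically closed. Let $\Phi(d)$ be the least value of $\deg(f)\cdot\rk(f)$ over all nonzero homogeneous identities $f$ of $\Mat_d(\F)$, in any finite number of variables. Such identities exist \cite{AL50}. An identity in dimension $d$ is an identity in every smaller dimension, so $\Phi$ is nondecreasing. All implied constants below are absolute.

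\begin{lemma}\label{lem:epoch}
Let $d$ be sufficiently large, and put $D=\log d$ and $P=\lfloor d^{1/40}\rfloor$. Suppose that $\Phi(d)\le2^{D^2}$. Then there is an integer
\[
n=2^{O(D^{2/3}(\log D)^{1/3})}
\]
such that $\Phi(n\delta)>P\,\Phi(\delta)$ for every prime $\delta\in[\sqrt d,d]$ different from the characteristic of $\F$.
\end{lemma}

\begin{proof}
Put
\[
\tau=\big\lceil(D/\log D)^{1/3}\big\rceil,\qquad r=\lceil D^4\rceil,\qquad R=4r,\qquad k=R^{\tau-1},\qquad B=2k^\tau.
\]
Let $i^*$ be the least integer with $k^{i^*}\ge2P$, and define
\[
n(i)=BR^i,\qquad\kappa(i)=Bk^{2i},\qquad n=n(i^*).
\]
We have $\log B=O(\tau^2\log D)$ and $R^{i^*}\le R\,(2P)^{1/(\tau-1)}$. This gives the stated bound on $n$. It also shows that $k,B=d^{o(1)}$.

Let $f$ be a nonzero homogeneous polynomial of degree $N$ and Hankel rank $m$, with $Nm\le P\Phi(\delta)$. We must show that $f$ is not an identity of $\Mat_{n\delta}(\F)$. We may assume that $N\ge1$.

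Suppose that a nonzero window $h$ of $f$ is an identity of $\Mat_\delta(\F)$. Then $\deg(h)\rk(h)\ge Nm/P$, while $\deg h\le N$ and $\rk(h)\le m$. Therefore
\begin{equation}\label{eq:hardwindows}
\rk(h)\ge m/P\qquad\text{and}\qquad\deg h\ge N/P.
\end{equation}
The first inequality is hypothesis (a) of Proposition~\ref{prop:step}. Put $L_0=\max(1,\lceil N/P\rceil-1)$. No nonzero homogeneous polynomial of degree at most $1$ is an identity. Together with the second inequality in \eqref{eq:hardwindows}, this shows that $\T(1,1)$ detects every nonzero window of degree at most $L_0$. Also, $N\le2PL_0\le k^{i^*}L_0$.

We prove by induction on $i\le i^*$ that $\T(n(i),\kappa(i))$ detects every nonzero window of $f$ of degree at most $k^iL_0$.

For $i\le\tau$, cut a word in the support of the window into $k^i$ factors of length at most $L_0$, and replace them one at a time by small tests. By Lemma~\ref{lem:glue}(1), their product lies in $\T(k^i,k^i)$. This suffices, because $k^i\le B$.

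For $i>\tau$, we apply Proposition~\ref{prop:step} with
\[
L=k^{i-1}L_0,\qquad\ell=k^{i-\tau}L_0,\qquad(n_1,\kappa_1)=(n(i-1),\kappa(i-1)),\qquad(n_2,\kappa_2)=(n(i-\tau),\kappa(i-\tau)).
\]
Then $2kL=B\ell$, and hypotheses (b) and (c) hold by induction. We check the two numerical conditions.

First, $\kappa_1\le B(2kP)^2$, so $\rho\le P^3d^{o(1)}$. Hence $k^7\rho^6\le d^{18/40+o(1)}<\sqrt d\le\delta$. Second, $m\le P\Phi(d)\le2^{D^2+D}$, so $\log M=O(D^2)$. Since $\log k\le D$, we get $1+\lceil\log k\rceil\log M\le r$.

Finally,
\begin{align*}
rn_1+k(B+n_2)&=\tfrac14BR^i+BR^{\tau-1}+BR^{i-1}\le n(i),\\
k\kappa_1+k(B+\kappa_2)&\le3k\,\kappa(i-1)\le\kappa(i).
\end{align*}
This completes the induction. The polynomial $f$ is a window of itself, so $\T(n,\kappa(i^*))$ detects it. By Lemma~\ref{lem:sound}, it is not an identity of $\Mat_{n\delta}(\F)$.
\end{proof}

\begin{proposition}\label{prop:phi}
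We have $\log\Phi(d)=\Omega\big((\log d)^{4/3}/(\log\log d)^{1/3}\big)$.
\end{proposition}

\begin{proof}
We may assume that $\Phi(d)\le2^{D^2}$, and we use the notation of Lemma~\ref{lem:epoch}. By Bertrand's postulate, for every positive integer $a$ the interval $(a,4a]$ contains two primes. So we can choose primes $\delta_0,\delta_1,\dots$, all different from the characteristic, with
\[
\lceil\sqrt d\rceil<\delta_0\le4\lceil\sqrt d\rceil,\qquad n\delta_j<\delta_{j+1}\le4n\delta_j.
\]
Let $t$ be the largest index with $\delta_t\le d$. Then $t=\Omega(D/\log(4n))=\Omega((D/\log D)^{1/3})$. Lemma~\ref{lem:epoch} and monotonicity give $\Phi(d)\ge\Phi(\delta_t)\ge P^t$, and $\log P=\Omega(D)$.
\end{proof}

\subsection{The Lower Bound and Its Consequences}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f$ be a nonzero identity of $\Mat_d(\F)$, and let $m=\rk(f)$. By Fact~\ref{fact:rank}(1), it suffices to prove the bound for $m$. We may assume that $\log m\le(\log d)^2$. Note that $m\ge2$, and that Hankel rank is unchanged by field extension.

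We claim that $f$ is an identity of $\Mat_{d'}(\overline\F)$ for some $d'\ge\sqrt d$. If $\F$ is infinite, take $d'=d$. If $\F$ is finite, let $\F'$ be its extension of degree $a=\lceil\log m\rceil$, and put $d'=\lfloor d/a\rfloor$. The algebra $\Mat_{d'}(\F')$ embeds in $\Mat_{ad'}(\F)$, so $f$ vanishes on it. We have $|\F'|\ge m>\deg f$ by Fact~\ref{fact:rank}(2). Hence the entries of $f$ on generic $d'\times d'$ matrices are zero polynomials, which proves the claim.

Over the infinite field $\overline\F$, every homogeneous component of an identity is an identity. Let $f_0$ be the lowest nonzero component of $f$. By Fact~\ref{fact:rank},
\[
m^2\ge\deg(f_0)\rk(f_0)\ge\Phi(d').
\]
The theorem follows from Proposition~\ref{prop:phi}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pit}]
The preceding proof shows that, for large $d$, a nonzero identity of Hankel rank at most $s$ satisfies $\log s\ge c_0(\log d)^{4/3}/(\log\log d)^{1/3}$. This forces $\log d=O((\log s)^{3/4}(\log\log s)^{1/4})$, which gives the function $\Delta$. For $d\ge\Delta(s)$, some entry of $f$ on generic $d\times d$ matrices is therefore a nonzero commutative polynomial. Its degree is less than $s$, so the Schwartz--Zippel lemma \cite{Sch80,Zip79} gives the probability bound.
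\end{proof}

For the corollary we pass from the linear matrix to a series by a Schur complement, as in the rank increment step of Arvind, Chatterjee and Mukhopadhyay \cite{ACM24}. We also use Amitsur's theorem that a polynomial which is nonzero on generic $d\times d$ matrices has nonzero determinant there \cite[Section~3.2]{Row80}.

\begin{proof}[Proof of Corollary~\ref{cor:pencil}]
If $T$ is invertible at a scalar point, there is nothing to prove. Otherwise, after shifting the variables by scalars and applying constant row and column operations, we have
\[
T=\begin{pmatrix}I_{s-1}-A&a\\b&c\end{pmatrix},
\]
where the entries of $A,a,b,c$ are homogeneous linear forms. Let $F=c-b(I-A)^{-1}a$. The span of $1$, $F$ and the $s-1$ entries of $(I-A)^{-1}a$ is closed under $h\mapsto x^{-1}h$. Hence $\rk(F)\le s+1$.

For a matrix tuple $p$ and an indeterminate $t$, we have
\[
\det T(tp)=\det\big(I-tA(p)\big)\,\det F(tp).
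\]
Since $T$ has noncommutative rank $s$, it follows that $F\ne0$. Let $F_N$ be its lowest nonzero homogeneous component, and let $p$ be a tuple of generic $d\times d$ matrices with $d\ge\Delta(s+1)$. By Fact~\ref{fact:rank}(3) and Theorem~\ref{thm:pit}, we have $F_N(p)\ne0$. Amitsur's theorem gives $\det F_N(p)\neq0$. This determinant is the coefficient of $t^{Nd}$ in $\det F(tp)$. So $\det T(tp)$ is a nonzero polynomial, and it has a nonzero value over the infinite field.
\end{proof}

\section{Discussion}\label{sec:discussion}

The proof bounds the rank of an identity by finding many independent identities of smaller matrices inside it. It leaves the following questions.

\begin{enumerate}
\item The exponential conjecture of Bogdanov and Wee remains open. Our argument distinguishes the separators by independent vectors in $\F^\delta$, so one application of Lemma~\ref{lem:epoch} can gain only a power of $\delta$. An exponential bound seems to need an idea that avoids this restriction.

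\item Can the exponent $4/3$ be raised to $2$? Much of the loss comes from giving each separator its own states, which forces the buffers to be much shorter than the pieces.

\item Is there an explicit hitting set of polynomial size for ABPs of size $s$ that consists of matrices of dimension $s^{o(1)}$?

\item For a linear matrix of full noncommutative rank, how does the required dimension grow with the commutative corank? Corollary~\ref{cor:pencil} covers corank one, where the Schur complement is a single series.
\end{enumerate}

\end{document}
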